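\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bL{\mathbf{L}}
\newcommand\bx{\mathbf{x}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\fS{\mathfrak{S}}
\newcommand\sB{\mathcal{B}}
\newcommand\sD{\mathcal{D}}
\newcommand\sE{\mathcal{E}}
\newcommand\sG{\mathcal{G}}
\newcommand\sH{\mathcal{H}}
\newcommand\sK{\mathcal{K}}
\newcommand\sL{\mathcal{L}}
\newcommand\sO{\mathcal{O}}
\newcommand\sZ{\mathcal{Z}}
\newcommand\F{\mathsf{F}}
\newcommand\eps{\varepsilon}
\newcommand\pt{\mathrm{pt}}
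\newcommand\loc{\mathrm{loc}}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\slope{sl}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\SW{SW}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\tr{tr}

\begin{document}
\title[Donaldson invariants of higher rank]
{Donaldson Invariants of Higher Rank and Seiberg--Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mari\~no and Moore predicted that the Donaldson invariants defined by
$\SU(N)$ gauge theory are determined, for every $N$, by the Seiberg--Witten
invariants. We prove this for all closed, oriented, smooth four-manifolds
with $b_1=0$ and $b^+\geq 2$. Each Donaldson invariant of rank $N$ is a
homogeneous polynomial of degree $N-1$ in the Seiberg--Witten invariants,
with universal coefficients. The proof uses a chain of $N-1$ monopole
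cobordisms. The contributions of reducibles in the lower levels of the
Uhlenbeck compactification are shown to be universal by a non-linear
excision argument, which requires no gluing maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The question behind this article is whether instantons of any rank can detect
more about a closed four-manifold than the Seiberg--Witten invariants do. For
rank two, a negative answer is the content of Witten's conjecture
\cite{Witten}. Mari\~no and Moore \cite{MM} extended the physical argument to
$\SU(N)$ and predicted a sum over $(N-1)$-tuples of Seiberg--Witten basic
classes. The invariants of rank $N$ were later constructed by Kronheimer
\cite{Kr}, whose calculations supported the prediction.

The natural approach, due to Pidstrigach and Tyurin \cite{PT}, is to use
non-abelian monopoles as a cobordism. As Feehan and Leness explain in
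\cite{FLKM}, it meets the same obstacle as the Kotschick--Morgan conjecture
\cite{KoM}: reducible solutions occur with arbitrarily many bubbles, and
their contributions must be shown to depend only on homotopy data. In higher
rank there are two further difficulties. The reducibles are themselves
non-abelian, so the cobordism has to be iterated, and some of them have
non-abelian stabilizers.

\subsection{Statement of results}
Let $X$ be a closed, connected, oriented, smooth four-manifold with
$b_1(X)=0$ and $b^+(X)\geq 2$, equipped with a homology orientation. A class
$w\in H^2(X;\ZZ)$ is \emph{coprime to $N$} if its value on some integral
homology class is. The Donaldson invariant $D^{N,w}_X$ is then a linear
function of the monomials
\begin{equation}
\label{eq:z}
z=\mu_{j_1}(h_1)\cdots\mu_{j_d}(h_d)\,
\mu_2(\pt)^{e_2}\cdots\mu_N(\pt)^{e_N},
\end{equation}
where $h_k\in H_2(X;\ZZ)$ and $2\leq j_k\leq N$; see
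\S\ref{subsec:Invariants}.

\begin{thm}
\label{thm:Main}
Fix $N\geq2$ and the integers $j_k$, $e_j$ in \eqref{eq:z}. There are
polynomials $P_\tau$ with rational coefficients, independent of the
four-manifold, for which the following holds. Let $X$ be as above, let $w$ be
coprime to $N$, and let $\Lambda$ be an integral lift of $w_2(X)$ with
$\Lambda^2>0$. Then
\begin{multline}
\label{eq:Main}
D^{N,w}_X(z)=\sum_{\ft_1,\dots,\ft_{N-1}}
\SW_X(\ft_1)\cdots\SW_X(\ft_{N-1})\\
\times P_\tau\big(\langle w,h_k\rangle,\langle\Lambda,h_k\rangle,
\langle c_1(\ft_i),h_k\rangle,h_k\cdot h_l\big).
\end{multline}
The $\ft_i$ range over the spin$^c$ structures on $X$. The index $\tau$
consists of the Euler characteristic $\chi(X)$, the signature $\sigma(X)$,
and the intersection matrix of $w,\Lambda,c_1(\ft_1),\dots,c_1(\ft_{N-1})$.
\end{thm}

There is no simple type hypothesis and no hypothesis on gluing maps. Since an
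auxiliary class $\Lambda$ always exists, we obtain:

\begin{cor}
\label{cor:Main}
Let $X$ and $X'$ be as above, let $N\geq 2$, and let $w$ be coprime to $N$.
\begin{enumerate}
\item Suppose that an isometry $H^2(X;\ZZ)\cong H^2(X';\ZZ)$ identifies the
Seiberg--Witten basic classes and their invariants, and takes $w$ to $w'$.
Then it identifies $D^{N,w}_X$ with $D^{N,w'}_{X'}$.
\item If the Seiberg--Witten invariants of $X$ vanish, then $D^{N,w}_X=0$. In
particular, $D^{N,w}_X=0$ whenever $b^+(X)$ is even.
\end{enumerate}
\end{cor}

For odd $N$, the instanton moduli spaces have even dimension whatever the
parity of $b^+(X)$, so the last assertion does not follow from a dimension
count. By the first assertion, the manifolds which Fintushel and Stern
\cite{FS} obtain from a $K3$ surface using two knots with the same Alexander
polynomial have the same Donaldson invariants in every rank.

\begin{rmk}
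Mari\~no and Moore also predict closed expressions for the coefficients in
\eqref{eq:Main}. We obtain coefficients from iterated residues of a universal
series, but we do not evaluate them. We do not treat the case $b_1(X)>0$.
\end{rmk}

\subsection{Outline}
The invariants are recalled in \S\ref{sec:Donaldson}. In
\S\ref{sec:Compactness} and \S\ref{sec:Integration} we define equivariant
integrals over moduli spaces, for any equation whose lower-order terms are
continuous in the Uhlenbeck topology. This needs only compactness and
transversality on each level separately.

In \S\ref{sec:Cobordism} we add trivial summands to the bundle, which gives
the lower levels as large a codimension as we wish. We then split off line
bundles one at a time, introducing a new spinor at each step. The Donaldson
invariant becomes an iterated residue of contributions of ideal abelian
solutions.

The main point is Theorem \ref{thm:Local}, which expresses such contributions
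through characteristic numbers. If a cut-and-paste operation is available on
each of $\ell+1$ disjoint collars, then $\ell$ bubbles must miss one of them,
and on that collar the operation can be undone by rotating the fields. An
inclusion-exclusion argument shows that the contribution is a cut-and-paste
invariant. The proof of Theorem \ref{thm:Main} is completed in
\S\ref{sec:Proof}.

\subsection{Related articles}
For $N=2$, a formula of the shape \eqref{eq:Main} was proved by Feehan and
Leness \cite{FLMemoir} under a hypothesis on gluing maps, and they derived
Witten's conjecture from it \cite{FLWitten}. For projective surfaces,
Mochizuki \cite{Moc} expressed the algebro-geometric invariants of every rank
through Seiberg--Witten invariants; see also \cite{GNY} and the survey
\cite{GKMT}. For smooth four-manifolds and $N=3$ there are calculations and
structure theorems in \cite{Culler,DX,DIS}. Zentner \cite{Zentner} set up the
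monopole cobordism in rank $N$ and proposed an induction on the rank. The
deformation in Step 4 of the proof of Proposition \ref{prop:Step} is a
version of his.

The scheme of \S\ref{sec:Cobordism} is modeled on that of Mochizuki. It uses
the master spaces of Thaddeus \cite{Th} and an analogue of the pairs of Joyce
and Song \cite{JS}. The integrals of \S\ref{sec:Integration} are in the
spirit of \cite{CMS,Nek}, and the use of holonomy to obtain perturbations
which survive bubbling follows \cite{Kr}. Permuting necks along a path of
rotations is Bauer's device \cite{Bauer}, introduced for abelian monopoles,
where there are no bubbles. The passage from cut-and-paste invariance to
characteristic numbers is classical \cite{KKNO}, and it plays here the role
which \cite{EGL} plays for Hilbert schemes.

\section{Donaldson invariants of higher rank}
\label{sec:Donaldson}

\subsection{Preliminaries}
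Cohomology is \v Cech cohomology with rational coefficients. A character of a
torus is identified with its equivariant first Chern class. For a unitary
connection $A$ we put $\F_A=\frac{i}{2\pi}F_A$. Let $\sH^+$ be the space of
self-dual harmonic forms on $X$, and let $[\,\cdot\,]$ denote $L^2$-orthogonal
projection onto it. A vector in $\sH^+$ is \emph{rational} if it is the
self-dual part of a class in $H^2(X;\QQ)$. The \emph{slope} of a bundle $F$
is the rational vector $\slope(F)=c_1(F)^+/\rk F$.

Let $W^+$ be a positive spinor bundle with a fixed spin$^c$ connection. For
$\phi\in W^+\otimes E$, let $Q(\phi)\in\Lambda^+\otimes i\mathfrak u(E)$ be
the part of $\phi\phi^*$ which is trace-free on $W^+$. We normalize it so
that $A$ contributes $\langle\F_A^+,Q(\phi)\rangle$ to the Weitzenb\"ock
formula for $\langle D_A^*D_A\phi,\phi\rangle$. If $\phi$ has singular values
$p,q$, then up to a common constant
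$|Q|^2=\frac12(p^4+q^4)+2p^2q^2$ and $|\tr Q|^2=\frac12(p^2-q^2)^2$. Thus
\begin{equation}
\label{eq:Q}
|\tr Q(\phi)|\leq|Q(\phi)|\quad\text{and}\quad |Q(\phi)|\geq c|\phi|^2
\end{equation}
for a constant $c>0$. If the Seiberg--Witten moduli space of $\ft$ has
dimension $2k\geq 0$, then $\SW_X(\ft)$ is the integral over it of the $k$th
power of the Euler class of the base-point fibration. Otherwise
$\SW_X(\ft)=0$.

\subsection{The invariants}
\label{subsec:Invariants}
We follow \cite{Kr,Culler,DX}. Let $E_N$ be a Hermitian bundle of rank $N$
with $c_1(E_N)=w$. For a universal bundle $\EE$, put
\[
\mu_j(\gamma)=c_j\big(\EE\otimes(\det\EE)^{-1/N}\big)/\gamma .
\]
Choose $c_2(E_N)$ so that the moduli space $M$ of projectively anti-self-dual
connections has dimension $\deg z$. If this is impossible, the invariant is
zero. For a generic metric no non-zero rational class is anti-self-dual, and
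since $w$ is coprime to $N$ the Uhlenbeck space $\bar M$ then contains no
reducibles. A small holonomy perturbation makes all its levels regular.

Write $z=\prod z_k$, where $z_k$ is the $\mu$-class of a point or surface
$\gamma_k$. It is defined on the open set $U_k\subset\bar M$ where no bubble
lies on $\gamma_k$. A geometric representative provides a closed set
$V_k\supset\bar M\setminus U_k$ and a lift of $z_k$ to
$H^*(U_k,U_k\setminus V_k)$. In general position $\bigcap V_k$ lies in the top
level, because a bubble costs $4N$ dimensions, while its position and the
conditions it releases return at most $4N-4$. The invariant $D^{N,w}_X(z)$ is
the integral over $M$ of the product of the lifts.

\subsection{Orientations}
\label{subsec:Orientations}
We use the following facts from \cite[\S3]{DonOrient}; see also
\cite[\S7.1]{DK}. For a Hermitian bundle $E$ of rank $r$, the determinant
line of $d_A^*+d_A^+$ on $\mathfrak u(E)$ has gauge-invariant orientations.
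Let $\bL=(L_1,\dots,L_r)$ be line bundles with $\sum c_1(L_i)=c_1(E)$, so that
$E$ differs from $\bigoplus L_i$ by the addition of instantons. An
orientation for the diagonal part of the operator on $\bigoplus L_i$, the
complex orientations for the summands $L_i^*\otimes L_j$ with $i<j$, and
linear excision together give an orientation $o(\bL)$. It does not depend on
where the instantons are placed. On $X$ we orient the diagonal part by the
homology orientation, and we orient $M$ using $o(w,0,\dots,0)$.

When $b^+(X)$ is odd, the ratio $o(\bL)/o(\bL')$ depends only on the
intersection numbers of the $L_i$ and $L_i'$. Indeed, $X$ then has an almost
complex structure, with canonical class $K_X$. Up to a universal sign for
each instanton and a sign independent of $\bL$, the orientation $o(\bL)$
differs from the complex orientation by the parity of
\[
\tfrac12\sum_{i<j}\big((L_j-L_i)^2-K_X\cdot(L_j-L_i)\big).
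\]
Now $\sum_{i<j}(L_j-L_i)=2\xi-(r-1)c_1(E)$ with $\xi=\sum(j-1)L_j$, and
$K_X\cdot\xi\equiv\xi^2\pmod 2$.

Every other sign below comes from reordering or conjugating factors whose
dimensions are given by the index theorem. So, for odd $b^+(X)$, the symbol
$\pm$ will always denote a sign determined by $\chi$, $\sigma$, the
intersection numbers of the classes involved, and our choices of integers.
For even $b^+(X)$ the signs will not matter.

\section{Uhlenbeck compactness and continuous perturbations}
\label{sec:Compactness}

\subsection{Ideal configurations}
Let $Y$ be a closed, oriented, Riemannian four-manifold, possibly
disconnected. Let $E\to Y$ be a Hermitian bundle of rank $r$, and let $\sG$
be its full group of $L^8_2$ unitary gauge transformations. A
\emph{configuration} consists of an $L^8_1$ unitary connection $A$, a point
of a finite-dimensional oriented manifold $P$ of \emph{parameters}, and
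finitely many \emph{fields}. A field is either a \emph{spinor}
$\phi\in L^8_1(W^+\otimes E)$ or a \emph{scalar} $u\in L^8_2(L^*\otimes E)$.
Each field has its own spinor bundle $W^+$ or line bundle $L$, with a fixed
smooth connection. There will never be more than $N$ spinors.

A torus $G$ acts on each field through a character. It also acts on $P$ and
on a finite-dimensional oriented vector space $\sO$, in which additional
equations will take their values.

An \emph{ideal configuration} $b$ of level $\ell$ is a point
$\bx\in\Sym^\ell(Y)$ together with a configuration on the bundle obtained
from $E$ by lowering $c_2$ at $\bx$. Its \emph{charge} is the measure
$(|F_A^-|^2-|F_A^+|^2)/8\pi^2+\delta_\bx$. Put
\[
\fS(b)=\big(\F_A^+,\ D_A\phi,\ (\nabla_A^*\nabla_A+1)u,\ 0\big)
\in\sE_b:=L^8\oplus\sO,
\]
with one entry for each field. The \emph{size} of $b$ is
$\|\fS(b)\|_{L^8}+\sum\|\phi\|_{L^2}$. Let $\sB$ be the set of gauge
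equivalence classes of ideal configurations of size at most $R$. We always
work near a compact set of solutions of some equation, and $R$ is any
constant larger than their sizes.

We say that $b_n\to b$ if the parameters converge, the charges converge
weakly, and there are bundle isomorphisms over $Y\setminus\bx$ under which
$A_n,\phi_n$ converge weakly in $L^8_{1,\loc}$ and $u_n$ converges weakly in
$L^8_{2,\loc}$. Away from $\bx$, the connections and spinors then converge in
$C^0$ and the scalars in $C^1$. A function on $\sB$ is \emph{smooth} if it is
continuous and, at each level $\ell$, is a smooth function of the
configuration and of the point of $Y^\ell$.

\begin{prop}
\label{prop:Compact}
The fields are uniformly bounded on $\sB$, and every sequence in $\sB$ with
convergent parameters has a convergent subsequence. If $b_n\to b$, then
$\fS(b_n)\to\fS(b)$ weakly in $L^8$. The space $\sB$ is locally compact and
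metrizable, and it admits smooth partitions of unity.
\end{prop}

\begin{proof}
The bound on $F_A^+$ bounds the energy and the level. On a ball of small
energy, Uhlenbeck's Coulomb gauge \cite{UhlLp} and the interior estimates for
the system $d^*a=0$, $d^+a+(a\wedge a)^+=F_A^+$ bound $a$ in $L^p_1$ for every
$p<4$; see \cite[\S4.3]{FLKM}, where the structure group plays no role. Then
$a\wedge a$ is bounded in $L^8$, and so $a$ is bounded in $L^8_1$. Patching
as in \cite[\S4.4]{DK} gives a weak limit outside a finite set. By
\cite[Theorem 2.1]{UhlChern}, a connection of small energy on a punctured
ball has an $L^2_1$ Coulomb gauge on the whole ball, and the same estimates
show that it is in $L^8_1$. The charge lost at each point is an integer, by
the Chern--Simons formula. It is positive wherever energy is lost, since
$|F_A^+|^2$ is uniformly integrable.

For $\beta\geq0$, the Weitzenb\"ock formula gives
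\[
\int|\phi|^{2\beta}|\nabla_A\phi|^2\leq C(1+\beta)^2
\int\big(|D_A\phi|^2|\phi|^{2\beta}+(1+|F_A^+|)|\phi|^{2\beta+2}\big).
\]
Kato's inequality and Moser iteration now bound $\|\phi\|_{L^\infty}$ and
$\|\nabla_A\phi\|_{L^2}$ in terms of $R$. The same argument applies to $u$.
The limiting fields satisfy their linear equations weakly across $\bx$,
because points have zero capacity, and so they have the required regularity.
This proves the assertions about sequences.

For almost every pair $y,y'$ in a component of $Y$ there is a unique minimal
geodesic from $y'$ to $y$. Let $g_{yy'}$ denote parallel transport along it.
Consider the integrals, against smooth test functions or sections, of the
charge and of the expressions
\begin{equation}
\label{eq:Wilson}
\tr(g_{y_0y_1}\cdots g_{y_ky_0}),\qquad
\langle g_{y_0y_1}\cdots g_{y_{k-1}y_k}\psi(y_k),\psi'(y_0)\rangle_E,
\end{equation}
where $\psi,\psi'$ are fields. Almost every geodesic polygon misses $\bx$, so
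these integrals are continuous on $\sB$ by dominated convergence. They are
smooth on each level. The expressions \eqref{eq:Wilson} determine the
holonomies and the transported fields at a base point up to a common unitary
transformation, and hence determine the configuration up to gauge. The charge
then determines $\bx$. So countably many smooth functions, together with the
parameters, separate the points of $\sB$, and the remaining assertions follow.
\end{proof}

\subsection{Perturbations}
\begin{defn}
A \emph{perturbation} on an invariant subset of $\sB$ is a
$\sG\times G$-equivariant assignment $\wp(b)\in\sE_b$ such that
$\wp(b_n)\to\wp(b)$ in norm whenever $b_n\to b$. A \emph{solution} is an ideal
configuration with $\fS(b)=\wp(b)$.
\end{defn}

The sets $\{\|\fS-\wp\|\leq\eps\}$ are closed, by weak lower semicontinuity.
On solutions of a single level, elliptic estimates show that convergence in
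$\sB$ is convergence in norm modulo gauge.

By dominated convergence, the holonomy perturbations of \cite{Kr} and the
term $Q(\phi)$ are continuous in this sense. So is the Hermitian endomorphism
\begin{equation}
\label{eq:Pi}
\Pi(\phi)(y)=\int_X g_{yy'}\,\tr_{W^+}(\phi\phi^*)(y')\,g_{yy'}^{-1}\,dy'
\end{equation}
of $E$ over $X$. If $\|\phi\|_{L^2}=1$, then $\Pi(\phi)$ is non-negative and
has trace one at every point. Its image lies in any parallel subbundle which
contains $\phi$.

\begin{lem}
\label{lem:Perturb}
\begin{enumerate}
\item A perturbation on a closed invariant subset of an invariant open set
$U\subset\sB$ extends to $U$.
\item A perturbation on $U$ is a uniform limit of perturbations $\wp'$ which
are smooth on each level, have compact derivative, and have the following
property. At every solution $b$, the part of the linearization of $\fS-\wp'$
which is invariant under the stabilizer of $b$ in $\sG\times G$ is surjective.
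\end{enumerate}
\end{lem}

\begin{proof}
Fix $b$, and choose a base point outside $\bx$ in each component of $Y$.
Given frames $e$ of $E$ at the base points, parallel transport along minimal
geodesics is a measurable unitary trivialization of $E$. It turns a fixed
vector $v$ in the model space $L^8\oplus\sO$ into a vector $v(A,e)$ of $\sE$.
This vector depends smoothly on $A\in C^0$. By dominated convergence, it is
continuous on the space of framed ideal configurations with no bubble at a
base point.

Points of that space are separated by the integrals above and their analogues
for polygons starting at the base points. Multiply $v(A,e)$ by a smooth bump
function made from finitely many of these integrals, and by a smooth function
on $\sB$ which vanishes near the configurations with a bubble at a base
point. Then average over $e$ and over $G$. Call the result an
\emph{elementary} perturbation. It has compact first derivative, and each of
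its derivatives is bounded on bounded sets of configurations. Taking
concentrated bump functions, we see that the values at $b$ of elementary
perturbations are dense in the stabilizer-invariant part of $\sE_b$.

A partition of unity now shows that any perturbation on a closed invariant
set is uniformly approximated there by a locally finite sum of elementary
ones. Truncating the norm and iterating, as in the proof of Tietze's theorem,
gives (1).

For (2), start with such a smooth approximation. Choose countably many
elementary perturbations whose values are dense in the above sense at every
point. Their linear combinations with sufficiently rapidly decreasing
coefficients form a Banach space of smooth perturbations. The configurations
of a given level and stabilizer are covered by countably many slices, on each
of which the invariant part of the equation is Fredholm. The universal
equation is transverse on each slice, and the Sard--Smale theorem applies.
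\end{proof}

The \emph{invariant index} of $b$ is the index of the stabilizer-invariant
part of the linearized equation together with the Coulomb gauge condition,
with the positions of the bubbles counted as variables. For connected $Y$,
the gauge condition contributes at most $r^2$ to the cokernel. So the
perturbations in (2) have no solutions of invariant index less than $-r^2$.

\section{Integration over moduli spaces}
\label{sec:Integration}

\subsection{The integral}
A \emph{problem} consists of a subtorus $\Gamma\subset G$, an invariant open
set $U\subset\sB$ over which $\sG\times\Gamma$ acts freely, a perturbation
$\wp$ on $U$, and an orientation as in \S\ref{subsec:Orientations}. The
operators on the fields have their complex orientations. Put $T=G/\Gamma$ and
$H_T=H^*(BT)$. The moduli space $Z=\{\fS=\wp\}/\Gamma$ is a locally compact
$T$-space.

Raising the level by one lowers the index of the curvature equation by $4r$,
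raises that of each Dirac equation by $2$, and adds $4$ position variables.
We fix an integer $\delta$ with
\begin{equation}
\label{eq:Codim}
\delta+3\leq 4r-2N-4 .
\end{equation}
Let $\alpha\in H^*(B\sG\times BG)$ have degree at most $\delta$. It defines a
$T$-equivariant class on the top level only. We shall define
\[
\int_Z\alpha\beta\in H_T\qquad\text{for }\beta\in H^*_{T,c}(Z).
\]

Suppose first that $T$ is trivial and that $\deg\alpha+\deg\beta$ is the
index $k$ of the top level. For other degrees the integral is zero. Choose a
compact set $C\subset U/\Gamma$ such that $\beta$ comes from the pair
$(Z\cap C,Z\cap\partial C)$. By continuity of \v Cech cohomology, $\beta$
extends to the corresponding pair for $Z_\eps=\{\|\fS-\wp\|\leq\eps\}$, if
$\eps$ is small. Any two extensions agree for smaller $\eps$. Take $\wp'$
within $\eps$ of $\wp$ as in Lemma \ref{lem:Perturb}, and let
$Z'\subset Z_\eps$ be its moduli space in the interior of $C$. The top level
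$Z'_0$ is an oriented $k$-manifold. By \eqref{eq:Codim}, its complement has
covering dimension at most $\deg\beta-3$. So $\beta|_{Z'}$ lifts uniquely to
$H^*_c(Z'_0)$, and we integrate its product with $\alpha$ over $Z'_0$.

Two choices of $\wp'$ are joined by a generic path within $\eps$ of $\wp$.
The lower levels of the resulting cobordism have dimension at most
$\deg\beta-2$, so $\beta$ lifts there as well. By Stokes' theorem the two
integrals agree.

For general $T$, add to the parameters a product $\mathbb S$ of spheres which
approximates $ET$, and divide by all of $G$. Integrating $\alpha\beta$ against
classes pulled back from $\mathbb S/T$ defines, by Poincar\'e duality, a class
in $H^*(\mathbb S/T)$. These classes are compatible as $\mathbb S$ increases,
because the smaller approximation is cut out transversely from the larger.
They define $\int_Z\alpha\beta$.

\begin{lem}
\label{lem:Rules}
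The integral is $H_T$-linear in $\beta$, is compatible with restriction to
open sets, and has the following properties.
\begin{enumerate}
\item In a one-parameter family of problems, in which the metric and the
fixed connections may also vary, a compactly supported class on the total
moduli space has the same integral at both ends.
\item Appending an equation $f=0$, where $f$ is a continuous equivariant map
to an oriented representation, multiplies $\beta$ by the pull-back under $f$
of the Thom class.
\item The integral is multiplicative for products of problems.
\item Append fields, parameters, equations, and circle factors of $\Gamma$,
with total index zero on the top level. Suppose that the solutions of the new
equations are proper over $U$, and that these equations have degree one over
each configuration of the top level. Then the integral of the pull-back of
$\alpha\beta$ equals that of $\alpha\beta$.
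\end{enumerate}
\end{lem}

\begin{proof}
Assertion (1) is the cobordism argument above. For (2), make the original
equation transverse first, and then make $f$ smooth and transverse on each
level of $Z'$. For (3), use a product of transverse perturbations, and
restrict to the diagonal torus using (2). For (4), make the original equation
transverse and then perturb only the new ones. The new moduli space maps
properly to $Z'$, preserves levels, and has degree one over $Z'_0$.
\end{proof}

\subsection{Localization}
Let $S\subset T$ be a subtorus. By the localization theorem
\cite[Chapter III]{Hsiang}, restriction from $H^*_{T,c}(Z)$ to
$H^*_{T,c}(Z^S)$ becomes an isomorphism when the characters non-trivial on
$S$ are inverted. So if $K$ is open and closed in $Z^S$, we obtain
\[
\int^{\loc}_K\alpha\beta\qquad\text{for }\beta\in H^*_{T,c}(K).
\]
This is a rational function whose denominator is a product of such
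characters. If $K$ is compact and $\beta=1$, we write it as
$\langle\alpha\rangle_K$. It equals the sum of the corresponding expressions
for the pieces of $K^T$.

\begin{lem}
\label{lem:Fixed}
The function $\langle\alpha\rangle_K$ depends only on the restriction of
$\wp$ to the $S$-fixed configurations near $K$. It is unchanged by a homotopy
of that restriction during which $K$ remains compact and $\sG\times\Gamma$
acts freely over it. Adding to $\sO$ a representation without $S$-fixed
vectors multiplies it by the Euler class. Adding such a representation to $P$
divides it by the Euler class.
\end{lem}

\begin{proof}
Extend the homotopy, with its given values at the two ends, by Lemma
\ref{lem:Perturb}(1). Then apply the localization theorem to the total moduli
space and use Lemma \ref{lem:Rules}(1). For the last two assertions we may
therefore use a product perturbation, and Lemma \ref{lem:Rules}(2),(3) apply.
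\end{proof}

From now on we specify a problem by writing its equations on the fixed
configurations only. Such a configuration is an orthogonal sum of parallel
weight spaces, with each field lying in one of them. The ranks and first
Chern classes of the weight spaces are locally constant.

\subsection{Frozen line bundles}
\label{subsec:Frozen}
Let $L$ be a line bundle with a fixed connection $A_0$. Consider a connection
$A$ on a line bundle, together with a nowhere vanishing scalar $u$ from $L$
to that bundle. There is a unique gauge in which $u$ is a positive function
$f$ and $A=A_0+a$. Put $v=(a,f-1)$. After the imaginary part of the scalar
equation is divided by $f$, the map $\fS$ differs by a perturbation from the
Fredholm operator
\[
\sD v=(d^+a,\ d^*a,\ d^*df),
\]
where we suppress constant factors. A \emph{freezing} is a choice of real
vector spaces to be added to $P$ and to $\sO$, and of a compact linear
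operator $\sK$, such that $\sD+\sK$ is invertible on the enlarged spaces. The
equation $(\sD+\sK)v=0$ has the single solution $v=0$, and we orient it so
that this solution counts positively. We freeze a sum of several line bundles
in the same way. The invertible operators of the form identity plus compact
have two components. So any two freezings are homotopic after stabilization
and, possibly, a reflection of a finite-dimensional summand.

\section{The monopole cobordisms}
\label{sec:Cobordism}

\subsection{The equations}
Return to $X$, $E_N$, $z$ and $\Lambda$. Fix a spin$^c$ structure with first
Chern class $\Lambda$. By twisting it, we obtain one with first Chern class
$\nu\Lambda$ for each odd $\nu$. As $\nu\to\infty$, the complex index of its
Dirac operator on a fixed bundle $F$ is
\begin{equation}
\label{eq:Index}
\rk(F)\,\nu^2\Lambda^2/8+O(\nu).
\end{equation}
Choose $\nu$ so that the index $n_0$ on $E_N$ is positive. Put
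$\delta=\deg z+2(n_0-1)$, choose $r=r_0+N$ satisfying \eqref{eq:Codim}, and let
\[
E=\CC^{r_0}\oplus E_N .
\]

We shall use fields $\psi_1,\dots,\psi_r$. For $i\leq r_0$, the field $\psi_i$
is a scalar for the trivial line bundle $L_i$. For $i>r_0$, it is a spinor
for the spin$^c$ structure $\fs_i$ with $c_1(\fs_i)=\nu_i\Lambda$. Here
$\nu_{r_0+1}=\nu$, and each later $\nu_i$ will be chosen large in terms of the
earlier ones. Each $\psi_i$ is rotated by its own circle. We denote the
equivariant parameter by $m_i$, with the sign chosen so that a weight space
containing $\psi_i$ has weight $m_i$.

Since $b^+\geq2$, we can choose $t_{r_0+1},\dots,t_r\in\sH^+$ so that no $t_i$
is a real multiple of a rational vector, and
\begin{equation}
\label{eq:Generic}
t_i-\xi\text{ and }t_{i+1}-\xi'\text{ are linearly independent for all
rational }\xi,\xi' .
\end{equation}

Let $r_0\leq j<r$, and let $L_{r_0+1},\dots,L_j$ be line bundles. The
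\emph{$j$th problem} has fields $\psi_1,\dots,\psi_{j+1}$, the torus $T_j$
rotating them, and $\Gamma=1$. We consider the fixed configurations
\[
L_1\oplus\dots\oplus L_j\oplus E',\qquad
\psi_i\in L_i\ \ (i\leq j),\qquad\psi_{j+1}\in E',
\]
where $E'$ has rank $r-j$. All spinors are required to satisfy $D_A\psi_i=0$
and $\|\psi_i\|_{L^2}=1$. The first $r_0$ line bundles are frozen, and the
other equations are
\begin{align}
\F^+&=s_iQ(\psi_i)+\eta_i&&\text{on }L_i,\quad r_0<i\leq j,
\label{eq:SW}\\
\F^+&=t_{j+1}\Pi(\psi_{j+1})+\zeta&&\text{on }E'.
\label{eq:Pair}
\end{align}
Here $s_i>0$ and $\zeta\in\sH^+$ are parameters, while
\[
\eta_i=t_i+\slope\big(E/(L_1\oplus\dots\oplus L_i)\big)-t_{i+1}/(r-i)
\]
is a constant. With $\Phi=\sqrt{s_i}\,\psi_i$, equation \eqref{eq:SW} is a
perturbed Seiberg--Witten equation for $\fs_i\otimes L_i$. By
\eqref{eq:Generic} it has no reducible solution, so its moduli space is
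compact. Equation \eqref{eq:Pair} determines $\zeta$ and bounds $\F^+$. If
$\psi_{j+1}$ lay in a proper parallel summand of $E'$, then taking traces
would show that $t_{j+1}$ is rational. So the fixed solutions form a compact
set $K_j$, over which $\sG$ acts freely.

For $r_0+2\leq k\leq j+1$ and $i<k$, we include in $\sO$ the character
$m_k-m_i$ with multiplicity $o_{ki}$. Writing $J_k=\nu_k^2\Lambda^2/8$, we set
\[
o_{ki}=\lceil(1+\tfrac1{2r})J_k\rceil\qquad(i<k-1),
\]
and we define $o_{k,k-1}$ by requiring $1+\sum_io_{ki}$ to be the index of the
Dirac operator of $\fs_k$ on $E$. By \eqref{eq:Index}, for large $\nu_k$,
\begin{equation}
\label{eq:Mult}
o_{k,k-1}\geq\big((r-k+2)-\tfrac12\big)J_k .
\end{equation}

Let $\EE$ be the universal bundle of rank $r$. Let $\EE'$ be the virtual
bundle of rank $N$ obtained by subtracting the characters
$m_1,\dots,m_{r_0}$. Put
\[
\alpha=z(\EE')\,\big(c_1(\EE'|_{\pt})/N-m_{r_0+1}\big)^{n_0-1},
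\qquad
I_j(L_{r_0+1},\dots,L_j)=\langle\alpha\rangle_{K_j}.
\]

\begin{prop}
\label{prop:Start}
We have $D^{N,w}_X(z)=\pm e_0I_{r_0}$, where $e_0$ is a product of integer
powers of the characters $m_i-m_k$, with exponents given by the index theorem.
\end{prop}

\begin{proof}
In \eqref{eq:Pair}, scale $t_{r_0+1}$ to zero and then turn on the small
holonomy perturbation of \S\ref{subsec:Invariants}. The action of $\sG$
remains free, by the choice of $t_{r_0+1}$ and of the metric. The trace of
the equation says that the determinant connection has harmonic curvature,
which determines it up to gauge. So the fixed set $K$ now maps to $\bar M$,
and its fibers are the projective spaces of harmonic spinors.

The factor $z_k(\EE')$ is defined on all configurations near $K$ with no
bubble on $\gamma_k$, and on $K$ it is the pull-back of $z_k$. Choose compact
sets $C_k\subset K$, lying over $\bar M\setminus V_k$, whose interiors cover
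$K$ outside a compact subset of the top level. The given trivialization of
$z_k$ on $C_k$ extends to an invariant neighborhood of $C_k$ in $\sB$, by
continuity of \v Cech cohomology. Near $K$, the class $\alpha$ therefore lifts
to a class whose support is closed in $\sB$ and misses the lower levels.

Near this support the problem has an equivariant finite-dimensional
reduction, and the usual localization formula \cite{AB} applies. The degree
of $\alpha$ is the virtual dimension of $K$. Hence only the leading term
$e_0$ of the Euler class of the virtual normal bundle contributes. On each
projective space the last factor of $\alpha$ is, up to sign, the $(n_0-1)$st
power of the hyperplane class, so its virtual fiber integral is $\pm1$. What
remains is the integral defining $D^{N,w}_X(z)$.
\end{proof}

\subsection{An a priori estimate}
\begin{lem}
\label{lem:Bound}
Let $F\to X$ have rank $n\geq2$. Suppose that
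\[
\F^+_A=sQ(\phi)+\omega+\zeta,\qquad D_A\phi=0,\qquad\|\phi\|_{L^2}=1,
\]
where $s\geq0$, $\zeta\in\sH^+$ and $\|\omega\|_{L^\infty}\leq C_0$. Then $s$,
$\zeta$ and $\|\F_A^+\|_{L^\infty}$ are bounded in terms of $C_0$, $n$,
$c_1(F)$, the metric and the spin$^c$ connection.
\end{lem}

\begin{proof}
Taking the trace gives $n\zeta=-s[\tr Q]+O(1)$. By the Weitzenb\"ock formula
and \eqref{eq:Q},
\[
0\geq s\big(\|Q\|_{L^2}^2-\tfrac1n\|[\tr Q]\|_{L^2}^2\big)-C
\geq\tfrac s2\|Q\|_{L^2}^2-C .
\]
Since $\|\phi\|_{L^2}=1$, the norm $\|Q\|_{L^2}$ is bounded below and
$[\tr Q]$ is bounded. This bounds $s$ and $\zeta$. The pointwise formula then
gives $d^*d|\phi|^2\leq C|\phi|^2$, because the quartic term has the favorable
sign. So $\phi$ is bounded, and hence so is $\F_A^+$.
\end{proof}

\subsection{The wall-crossing formula}
\begin{prop}
\label{prop:Step}
Let $r_0\leq j\leq r-2$, and fix $L_{r_0+1},\dots,L_j$. For all sufficiently
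large $\nu_{j+2}$,
\[
I_j(L_{r_0+1},\dots,L_j)=\sum_{L_{j+1}}\pm
\operatorname*{Res}_{m_{j+2}=m_{j+1}}I_{j+1}(L_{r_0+1},\dots,L_{j+1}).
\]
The terms vanish outside a finite set of $L_{j+1}$ which is independent of
$\nu_{j+2}$.
\end{prop}

\begin{proof}
Write $n=r-j$, $\phi=\psi_{j+1}$, $\phi'=\psi_{j+2}$, $t=t_{j+1}$,
$t'=t_{j+2}$ and $J=J_{j+2}$.

\emph{Step 1: adding a spinor.}
Append to the $j$th problem the field $\phi'$, with $D_A\phi'=0$ and
$\|\phi'\|_{L^2}=1$. Divide by the circle $\Gamma$ which rotates it, and add to
$\sO$ the characters with multiplicities $o_{j+2,i}$. Over a configuration of
the top level, we are intersecting a projective space of virtual dimension
$\sum_io_{j+2,i}$ with that number of hyperplanes. By Lemma
\ref{lem:Rules}(4), the integral is unchanged up to sign.

At a fixed point over $K_j$, the spinor $\phi'$ lies in $E'$ or in one of the
$L_i$. In the second case the $o_{j+2,i}$ equations are invariant under the
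stabilizer. The invariant index is then at most
\[
2J-2(1+\tfrac1{2r})J+O(\nu_{j+2}),
\]
which tends to $-\infty$. By Lemmas \ref{lem:Perturb} and \ref{lem:Fixed},
these fixed points contribute zero. We keep only those with $\phi'\in E'$.

\emph{Step 2: the master space.}
Add a parameter $y\in\CC$. Let $\Gamma$ act on $y$ with weight one, and let a
new circle, with equivariant parameter $\epsilon$, rotate $y$ alone. Let $T_j$
act on $\phi'$ as it does on $\phi$. On the $T_j$-fixed configurations with
$\phi,\phi'\in E'$, replace \eqref{eq:Pair} by
\begin{equation}
\label{eq:Master}
\F^+=sQ(\phi)+t\,\Pi(\phi)+t'\,\Pi(\phi')+\zeta,\qquad s=|y|^2 .
\end{equation}
By Lemma \ref{lem:Bound}, the solutions form a compact set $\hat K$. The
bound on their energy is independent of $\nu_{j+2}$, because
$0\leq\Pi(\phi')\leq1$. So their parallel summands have finitely many
topological types, independently of $\nu_{j+2}$.

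Call a non-zero parallel summand $F\subset E'$ a \emph{block} if each of
$\phi,\phi'$ lies in $F$ or in $F^\perp$. Taking the trace on a block gives
\begin{equation}
\label{eq:Slope}
\rk(F)\big(\slope(F)-\zeta\big)
=\iota\big(s[\tr Q(\phi)]+t\big)+\iota't',
\end{equation}
where $\iota,\iota'\in\{0,1\}$ record whether $F$ contains $\phi,\phi'$.

If $s=0$, there is no proper block. Otherwise, comparing \eqref{eq:Slope} for
$F$ and $F^\perp$ would show that $t$ differs from a rational vector by a real
multiple of $t'$. The same holds when $t'$ is scaled to zero. So the problem
obtained by setting $y=0$ is homotopic to that of Step 1, and its localized
integral is $\pm I_j$.

For any $s$, there is no decomposition into three blocks
$F_1\oplus F_2\oplus F_0$ with $\phi\in F_1$ and $\phi'\in F_2$. Otherwise,
comparing $F_2$ with $F_0$ would show that $t'$ is rational.

\emph{Step 3: removing the stabilizers.}
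By Step 2, the group $\sG\times\Gamma$ fails to act freely only at solutions
with $y\neq0$ for which $\phi$ and $\phi'$ generate a proper parallel
subbundle $F\subset E'$. These solutions form a compact set $C$. It is
disjoint from the closed set $C'$ of configurations for which either $y=0$ or
$\phi,\phi'$ lie in complementary blocks.

At a configuration near $C$, every element of the stabilizer in
$\sG\times G$ has the same character on $\phi$ and on $\phi'$, since otherwise
its eigenspaces would separate them. So the $o_{j+2,j+1}$ equations are
invariant. If the configuration is $T_j$-fixed and $F\neq E'$, then the
invariant part of the Dirac operator for $\phi'$ acts on $F$, which has rank
at most $n-1$. By \eqref{eq:Index} and \eqref{eq:Mult}, the invariant index is
at most
\[
2(n-1)J-2(n-\tfrac12)J+O(\nu_{j+2}),
\]
which again tends to $-\infty$.

Approximate the equation as in Lemma \ref{lem:Perturb}(2). Use a cutoff
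function to make this change near $C$ but not near $C'$. If the change is
small, then $\hat K$ remains compact, and any solution with a non-trivial
stabilizer in $\sG\times\Gamma$ lies where the cutoff function is one. So there
is no such solution.

The function $\langle\alpha\rangle_{\hat K}$ is now defined. It is regular at
$\epsilon=0$, because the factors of its denominator are non-trivial on
$T_j$. It is also the sum of the contributions of the fixed points of the new
circle, which are the points of $\hat K\cap C'$.

Along $y=0$, the parameter $y$ is a section of a line bundle with Euler class
$\epsilon+c$, where $c$ is a non-equivariant class on a compact space and so
is nilpotent. By Lemma \ref{lem:Rules}(2), the contribution is the localized
integral of $\alpha/(\epsilon+c)$ for the problem with $y=0$. Its residue at
$\epsilon=0$ is $\pm I_j$.

The other fixed points have $E'=F_1\oplus F_2$, with $\phi\in F_1$,
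$\phi'\in F_2$ and $s>0$. Near them we use $\Gamma$ to make $y$ positive. The
torus then becomes $T_{j+1}$, with $m_{j+2}=m_{j+1}\pm\epsilon$. Thus $I_j$ is
a signed sum of the residues of their contributions.

\emph{Step 4: the terms with $\rk F_1\geq2$ vanish.}
Put $n_i=\rk F_i$. On these fixed configurations, subtract
$\theta s[\tr Q(\phi)]/n_1$ from the right-hand side of \eqref{eq:Master} on
$F_1$, where $0\leq\theta\leq1$. The traces on $F_1$ and $F_2$ give
\begin{equation}
\label{eq:Theta}
(1-\theta)\,s[\tr Q(\phi)]
=n_1\big(\slope(F_1)-\slope(F_2)+t'/n_2\big)-t .
\end{equation}
The right-hand side is non-zero by \eqref{eq:Generic}. So $s$ stays away from
zero, and there are no solutions at $\theta=1$. The new term is a harmonic
multiple of the identity, so Lemma \ref{lem:Bound} applies to $F_1$, and the
family of solutions is compact.

It remains to check that $\sG$ acts freely throughout. As in Step 2, the
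spinor $\phi'$ lies in no proper parallel summand of $F_2$. If $\phi$ lay in a
proper parallel summand of $F_1$, then comparing that summand with its
complement in $F_1$ would give $s[\tr Q(\phi)]=\xi-t$, with $\xi$ rational. By
\eqref{eq:Theta}, $t'$ would then differ from a rational vector by a multiple
of $t-\xi$, contrary to \eqref{eq:Generic}. So the contribution vanishes, by
Lemma \ref{lem:Fixed}.

\emph{Step 5: the terms with $\rk F_1=1$.}
Write $F_1=L_{j+1}$. The equation on $F_2$ is \eqref{eq:Pair} for the
$(j+1)$st problem, and it forces $t+\zeta=\eta_{j+1}$. So we may deform
$t+\zeta$ linearly to $\eta_{j+1}$ in the equation on $F_1$ without changing
the solutions. The contribution is therefore $\pm I_{j+1}$. The last
assertion of the proposition follows from the energy bound in Step 2.
\end{proof}

\section{Excision and the contribution of an ideal reducible}
\label{sec:Excision}

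\subsection{The local invariants}
A \emph{decorated manifold} is a closed, oriented four-manifold $Y$ together
with line bundles $L_1,\dots,L_r$, spin$^c$ structures
$\fs_{r_0+1},\dots,\fs_r$, classes $h_1,\dots,h_d\in H_2(Y;\ZZ)$, and a finite
set $h_0$ of points. We place no condition on the Betti numbers of $Y$.

Take as fields a scalar $u_i$ for each $L_i$ and a spinor $\phi_k$ for each
$\fs_k$. Let $G$ be the torus which rotates them independently, with
parameters $\lambda_i$ and $m_k$. Consider the $G$-fixed configurations in
which the spinors vanish, the connection is a sum of connections on the
$L_i$, each $u_i$ is a nowhere vanishing map to the $i$th summand, and there
are $\ell$ bubbles. Freeze the $L_i$ as in \S\ref{subsec:Frozen}. The fixed
solutions then form a copy of $\Sym^\ell(Y)$. If $Y$ is disconnected, we are
taking the union over the bundles $E$ given by all distributions of the
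bubbles. The freezing orients the diagonal part of the operator, and we use
the resulting orientation $o(\bL)$.

Write $\sZ_\ell(Y;\alpha)$ for the localized integral. By Lemmas
\ref{lem:Rules} and \ref{lem:Fixed}, it does not depend on the metric, the
fixed connections or the freezing. For each class $\ch_i(\EE)/h_k$ of positive
degree, where $0\leq k\leq d$, introduce a variable $\vartheta_{ik}$ of the
same degree. Modulo monomials of degree greater than $\delta$ in these
variables, put
\[
\sZ(Y)=\sum_{\ell\geq0}q^\ell\,
\sZ_\ell\Big(Y;\exp\sum_{i,k}\vartheta_{ik}\ch_i(\EE)/h_k\Big).
\]
Let $e(Y)^{-1}$ be the constant term. For $\ell=0$ there is a single fixed
point, which lies in the top level. So $e(Y)$ is the Euler class of the index
of the linearized equations there. It is a product of powers of the characters
$\lambda_i-\lambda_j$ and $\lambda_i-m_k$, with exponents given by the index
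theorem.

\begin{thm}
\label{thm:Local}
The series $\sL(Y)=\log\big(e(Y)\sZ(Y)\big)$ is a linear function of
$\chi(Y)$, $\sigma(Y)$, the cardinality of $h_0$, and the pairwise
intersection numbers of the classes $c_1(L_i)$, $c_1(\fs_k)$ and
$h_1,\dots,h_d$. The coefficients do not depend on $Y$.
\end{thm}

\subsection{Cutting and pasting}
Let $\Sigma$ be a closed, oriented three-manifold. Suppose that $Y$ contains
three disjoint oriented copies of $[0,1]\times\Sigma$. Suppose that on these
the line bundles and spin$^c$ structures are pulled back from the same data on
$\Sigma$, and that the $h_k$ are represented by cycles which avoid them.
Cutting along the three copies of $\Sigma$ and regluing by a cyclic permutation
gives a decorated manifold $Y_1$. Repeating this gives $Y_2$, and then
$Y_3=Y_0=Y$.

\begin{prop}
\label{prop:Cut}
We have $\sZ(Y_1)=\sZ(Y)$.
\end{prop}

\begin{proof}
Fix $\ell$ and a monomial $\alpha$ in the classes $\ch_i(\EE)/h_k$. Use the
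same product metric and product connections on the three copies. Choose
disjoint closed intervals $J_0,\dots,J_\ell$ in $(0,1)$, and call the union of
the three copies of $J_i\times\Sigma$ the \emph{$i$th collar}. For
$I\subset\{0,\dots,\ell\}$, let $Y_I$ be obtained by regluing at the right end
of the $i$th collar for each $i\in I$. Then $Y_I\cong Y_{|I|}$. We shall prove
that
\begin{equation}
\label{eq:Alt}
\sum_I(-1)^{|I|}\sZ_\ell(Y_I;\alpha)=0 .
\end{equation}
This suffices. Applied to $Y_0$, $Y_1$ and $Y_2$, it says that the function
$k\mapsto\sZ_\ell(Y_k;\alpha)$ on $\ZZ/3$ is annihilated by a power of the
difference operator. That operator is diagonalizable, so the function is
constant.

\emph{Step 1: rotating the fields.}
Regard $u=(u_1,\dots,u_r)$ as a map from $\bigoplus L_i$ to $E$. Where it is
invertible, there is a unique gauge in which it is a positive Hermitian
endomorphism $f$. In that gauge write $A=A_0+a$, where $A_0$ is the sum of the
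fixed connections, and put $v=(a,f-1,\phi)$. The scalar component of $\fS$ is
$(d_{A_0}^*a)f+\nabla_{A_0}^*\nabla_{A_0}f$ plus terms of lower order. For
$\xi$ skew-Hermitian and $\eta$ Hermitian, the map
$(\xi,\eta)\mapsto\xi f+\eta$ is a pointwise isomorphism. Using it to identify
the target, we have
\[
\fS=\big(d_{A_0}^+a,\ d_{A_0}^*a,\ \nabla_{A_0}^*\nabla_{A_0}f,\
D_{A_0}\phi\big)+\text{a smooth pointwise function of }(v,\nabla_{A_0}f).
\]

The cyclic permutation matrix lies in $\SO(3)$. Choose a smooth path
$\varrho_i:J_i\to\SO(3)$ from the identity to this matrix, constant near both
ends. Let $\sB_I$ be the space of ideal configurations on $Y_I$. Let
$C_i\subset\sB_I$ be the set where the open $i$th collar contains no bubble,
$u$ is invertible on it, and
\[
\sum_{\text{three copies}}\big(|a|^2+|f-1|^2\big)\leq\tfrac14
\]
at each of its points. This set is closed: by the formula for $\fS$ and
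interior elliptic estimates, $a$ is bounded in $L^8_{1,\loc}$ on the open
collar, so no bubble forms there. Define the open set $O_i\subset C_i$ in the
same way, using the closed collar and strict inequality.

For $i\notin I$, view $v$ on the $i$th collar as a triple of sections over
$J_i\times\Sigma$, and replace it by $\varrho_iv$. The result agrees with $v$
at the left end and with the permuted triple at the right end. It therefore
defines a configuration on $Y_{I\cup\{i\}}$. We obtain a $G$-equivariant
homeomorphism $\rho_i$ between neighborhoods of $C_i$ in $\sB_I$ and in
$\sB_{I\cup\{i\}}$, which is a diffeomorphism on each level. It lifts to $\sE$
by applying $\varrho_i$ to the target. The maps $\rho_i$ commute with each
other and preserve all the sets $C_k$ and $O_k$. They and their inverses take
sets of bounded size to sets of bounded size, so we may enlarge the $\sB_I$
to be saturated under them.

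The commutator of $\varrho_i$ with the displayed linear operator involves only
$v$ and $\nabla_{A_0}f$. On a region without bubbles, these converge uniformly
along convergent sequences in $\sB_I$. Hence \emph{$\rho_i$ carries $\fS$ to
$\fS$ plus a smooth perturbation}.

\emph{Step 2: compatible equations.}
On the fixed configurations, the formula $v\mapsto\varrho_iv$ makes sense
wherever the bubbles are. It is linear and conjugates $\sD$ to $\sD$ plus a
compact operator. So a freezing on $Y$ is carried to a freezing on each $Y_I$.
We use these freezings.

Choose extensions $\wp_I$ by induction on $|I|$, so that $\rho_i$ identifies
$\fS-\wp_{I\setminus\{i\}}$ with $\fS-\wp_I$ on $C_i$ for each $i\in I$. This
prescribes $\wp_I$ on a closed set, namely the union of the fixed
configurations and these $C_i$. The prescriptions agree on overlaps because
the $\rho_i$ commute, so Lemma \ref{lem:Perturb}(1) applies.

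\emph{Step 3: orientations.}
Near the fixed solutions, each $\rho_i$ preserves the orientation of the top
level over $O_i$. For $\ell=0$ it is enough to check this at $v=0$. There the
derivative of $\rho_i$ is $G$-equivariant, so it respects the complex
orientations of the non-trivial weight spaces, and it respects the freezings
by construction.

For $\ell>0$, consider a configuration of the top level near a fixed solution
in $O_i$. Relative to the trivialization on the $i$th collar, its bundle is
obtained from $\bigoplus L_i$ by adding $\ell$ instantons in balls outside that
collar. Determinant lines and $\rho_i$ are defined without any bound on the
size. So we may deform the configuration to one which equals $v=0$ outside
those balls. Since $\rho_i$ is the identity near the balls, it commutes with
the excision isomorphisms which define $o(\bL)$. This reduces the claim to the
case $\ell=0$.

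\emph{Step 4: cancellation.}
Let $\sB_*$ be obtained from the disjoint union of the $\sB_I$ by identifying
the closed sets $C_i$ under the maps $\rho_i$. It is a locally compact
Hausdorff $G$-space, and each $\sB_I$ embeds in it as a closed subset. Since
$\ell$ points cannot meet $\ell+1$ disjoint collars, \emph{every fixed solution
lies in some $O_i$}. We may therefore restrict attention to $\bigcup O_i$.

By Step 2, the moduli spaces glue to a subspace of $\sB_*$. The localization
theorem gives a compactly supported equivariant class $\beta$ on this subspace
whose restriction to the fixed solutions is a non-zero element of $H_G$. It
suffices to prove that the alternating sum of the integrals of $\alpha\beta$
is zero. Here $\alpha$ is a class on the top level of $\sB_*$, because the
$\rho_i$ preserve the universal bundle over the cycles $h_k$.

Pass to a finite approximation of the Borel construction, and multiply $\beta$
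by a class from its base so that $\alpha\beta$ has degree equal to the
dimension $k$. The transverse approximations can be chosen compatibly with the
$\rho_i$. Indeed, for a point $b$, take a bump function or elementary
perturbation whose support lies in the domain of $\rho_i$ if $b\in C_i$, and
misses $C_i$ otherwise. Transport it by all composites of the $\rho_i^{\pm1}$
with $b\in C_i$. The resulting collections are compatible, and the proof of
Lemma \ref{lem:Perturb}(2) can be carried out with them.

The top levels of the perturbed moduli spaces are oriented $k$-manifolds
$Z_I$. Their union $Z_*\subset\sB_*$ has covering dimension at most $k$. As in
\S\ref{sec:Integration}, the class $\alpha\beta$ lifts to $H^k_c(Z_*)$. By the
Mayer--Vietoris sequence, this group is generated by the images of the groups
$H^k_c(Z_*\cap O_i)$. For a class supported in $O_i$, the integrals over $Z_I$
and $Z_{I\cup\{i\}}$ are equal, by Step 3. They cancel in the alternating sum,
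which proves \eqref{eq:Alt}.
\end{proof}

\subsection{Characteristic numbers}
\begin{proof}[Proof of Theorem \ref{thm:Local}]
By Lemma \ref{lem:Rules}(3), $\sL$ is additive under disjoint union. Let
$A\cup B$ and $A'\cup B'$ be decorated manifolds, split along copies of the
same $\Sigma$, with the same data there and with the cycles avoiding it. Apply
Proposition \ref{prop:Cut} to the disjoint union of $A\cup B$ and two copies
of $A'\cup B'$. We find
\begin{equation}
\label{eq:Four}
\sL(A\cup B')-\sL(A\cup B)=\sL(A'\cup B')-\sL(A'\cup B).
\end{equation}
Take $B$ and $A'$ to be balls, and $B'$ to be a ball with one marked point.
This shows that each point of $h_0$ adds a constant to $\sL$. So we may assume
that $h_0$ is empty.

Replace $h_1,\dots,h_d$ by the dual line bundles, and the $\fs_k$ by their
differences from $\fs_r$. A decorated manifold is then a spin$^c$ manifold
with a map to a product $B$ of copies of $\CC\mathbb P^\infty$. A bordism of
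such manifolds is a sequence of handle attachments, and the data are trivial
on each handle. A $k$-handle replaces $S^{k-1}\times D^{5-k}$ by
$D^k\times S^{4-k}$. Apply \eqref{eq:Four}, with $A'$ another copy of
$D^k\times S^{4-k}$. It shows that $\sL$ changes by a constant $c_k$ which
depends only on $k$. Cancelling pairs of handles give $c_k+c_{k+1}=0$, so
$c_k=(-1)^k\sL(S^4)$. The Euler characteristic changes by $2(-1)^k$. Hence
\[
\sL(Y)-\tfrac12\chi(Y)\sL(S^4)
\]
is a homomorphism from $\Omega_4^{\mathrm{Spin}^c}(B)$ to a rational vector
space. Rationally this bordism group is $H_4(B\mathrm{Spin}^c\times B)$, whose
dual is spanned by $p_1$ and the products of classes of degree two.
\end{proof}

\section{Proof of main theorem}
\label{sec:Proof}

\subsection{Separation of the Seiberg--Witten invariants}
In the last problem of \S\ref{sec:Cobordism}, where $j=r-1$, the bundle $E'$
is a line bundle $L_r$. The fixed set is
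\[
K_{r-1}=M_{r_0+1}\times\dots\times M_r\times\Sym^\ell(X),\qquad
\ell=c_2(E)-\sum_{i<k}L_i\cdot L_k .
\]
It is empty if $\ell<0$. For $i<r$, the space $M_i$ is a Seiberg--Witten moduli
space for $\fs_i\otimes L_i$. The space $M_r$ is the projective space of
harmonic spinors on $L_r$. Let $2d_i$ be the expected dimension of $M_i$, and
let $n_i$ be the complex index of the Dirac operator of $\fs_i\otimes L_i$.
Decorate $X$ with these line bundles and spin$^c$ structures, the classes
$h_k$, and one point.

\begin{prop}
\label{prop:End}
Put $\lambda_i=m_i$ for $i\leq r_0$, and $\lambda_i=m_i+x_i$ for $i>r_0$. Then
\[
\gamma=\sZ_\ell(X;\alpha)\prod_{i>r_0}x_i^{n_i}
\]
is regular at $x=0$. Let $\gamma_d$ be the coefficient of $\prod x_i^{d_i}$ in
its Taylor series, taken to be zero unless all the $d_i$ are non-negative
integers. Then
\[
I_{r-1}=\pm\,\gamma_d\prod_{k,i}(m_k-m_i)^{o_{ki}}
\prod_{r_0<i<r}\SW_X(\fs_i\otimes L_i).
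\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:Fixed}, the characters $m_k-m_i$ in $\sO$ contribute the
displayed factor, and we discard them. For $r_0<i<r$, replace $(s_i,\psi_i)$ by
the unnormalized spinor $\phi_i=\sqrt{s_i}\,\psi_i$. Put $\phi_r=\psi_r$.

\emph{Step 1: adding scalars.}
Fix a connection on each $L_i$ with $i>r_0$. Since $b_1(X)=0$, the $i$th
summand of a fixed configuration has a unitary identification $g_i$ with $L_i$
which puts its connection in Coulomb gauge, and $g_i$ is unique up to a
constant. The line spanned by $(\nabla_A^*\nabla_A+1)g_i$ in
$L^8(L_i^*\otimes E)$ depends continuously on the fixed configuration. Extend
this equivariant line bundle to a neighborhood of $K_{r-1}$, and extend its
inclusion by the argument of Lemma \ref{lem:Perturb}(1). Let $p_i$ be the
$L^2$-orthogonal projection onto it.

Append a scalar $u_i$, a parameter $\kappa_i\in\CC$, and the equations
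\[
(\nabla_A^*\nabla_A+1)u_i=\kappa_i\,p_iu_i,\qquad\|u_i\|_{L^2}=1,
\]
and divide by the circle which rotates $u_i$. The operator on the left is
positive, and $p_i$ has rank one. So these equations have a unique solution up
to phase, and it is non-degenerate. By Lemma \ref{lem:Rules}(4), the integral
is unchanged. On the fixed configurations, $u_i$ is a multiple of $g_i$.

We now have the fields and the torus $G$ of \S\ref{sec:Excision}. The
subtorus $\Gamma$ rotates the new scalars. Let $S\subset G$ be the subtorus on
which all the characters $x_i$ are trivial. It maps isomorphically to
$G/\Gamma$. Near the solutions, the $S$-fixed configurations are described by
the bubbles and by a vector $v$ in a Banach space. The components of $v$ are
the diagonal entries of $a$ and $f-1$, the spinors $\phi_i\in L_i$, and the
parameters. The equations have the form $\sD v=\wp(v)$. Here $\sD$ is a linear
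Fredholm operator, which now includes the Dirac operators, and $\wp$ is a
compact map which does not depend on the bubbles.

\emph{Step 2: finite-dimensional approximation.}
On the frontier of a compact neighborhood of the solutions in the topology of
$\sB$, the norm of $\sD v-\wp(v)$ is bounded below. As in \cite{BF}, we may
therefore deform $\wp$ to a nearby equivariant map with values in a
finite-dimensional invariant subspace $W$. Choose $W$ to span the cokernel of
$\sD$, and put $V=\sD^{-1}(W)$.

Consider the $G$-equivariant problem with an additional parameter
$\omega\in W$, whose equation on the $S$-fixed configurations is
$\sD v=\omega$. We do not yet divide by $\Gamma$. Its $S$-fixed solutions form
$\Omega\times\Sym^\ell(X)$, where $\Omega\subset V$ is the convex open set on
which $f>0$.

The localized integral of $\alpha$ times the Thom class of the origin in
$\Omega$ is $\pm\gamma$. Indeed, by Lemma \ref{lem:Rules}(2) we may append the
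equation that a projection of $v$ to $V$ vanishes. On the $G$-fixed
configurations the equations then form a freezing. By Lemma \ref{lem:Fixed},
the non-trivial weight spaces of $V$ and $W$ contribute the ratio of their
Euler classes, which is $\prod x_i^{n_i}$. It follows that the denominator of
$\gamma$ involves only characters non-trivial on $S$. So $\gamma$ is regular at
$x=0$.

\emph{Step 3: dividing by $\Gamma$.}
Add a parameter $\upsilon\in\mathbb S=(\CC^k\setminus0)^N$, on which $G$ acts
through the characters $x_i$, and divide by $\Gamma$. Put
$\Omega'=(\Omega\times\mathbb S)/\Gamma$. Every class in $H^*_c(\Omega')$ is the
product of the Thom class with a class from $\mathbb S/\Gamma$. The definition
of the equivariant integral therefore gives
\begin{equation}
\label{eq:Gamma}
\int^{\loc}_{\Omega'\times\Sym^\ell(X)}\alpha\beta
=\pm\int_{\Omega'}\gamma\beta\qquad\text{for }\beta\in H^*_c(\Omega'),
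\end{equation}
where $\gamma$ is expanded in powers of the classes $x_i$.

The spinors $\phi_i$ are non-zero on the compact set of solutions of
$\sD v=\wp(v)$. So, for large $k$, there is an equivariant linear map
$\upsilon_0$ which takes that set into $\mathbb S$. By Lemmas
\ref{lem:Rules}(4) and \ref{lem:Fixed}, we recover the integral of Step 1 by
appending the equations $\omega=\wp(v)$ and $\upsilon=\upsilon_0(v)$. By Lemma
\ref{lem:Rules}(2), that integral is \eqref{eq:Gamma}, with $\beta$ the Thom
class of these equations.

The same manipulations, applied to the abelian equations alone, show that
$\int_{\Omega'}\gamma\beta$ is the value of $\gamma$ on the product of the
fundamental classes of the generically perturbed $M_i$. On $M_i$, the class
$x_i$ is, up to sign, the Euler class of the base-point fibration. So
$x_i^{d_i}$ has integral $\pm\SW_X(\fs_i\otimes L_i)$ for $i<r$, and $\pm1$ for
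$i=r$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{thm:Main}]
Apply Proposition \ref{prop:Start}, then Proposition \ref{prop:Step} a total
of $N-1$ times, and then Proposition \ref{prop:End}. At each stage we keep a
finite set of tuples of line bundles. We take it to include those which can
contribute and those for which every $\fs_i\otimes L_i$ has non-zero
Seiberg--Witten invariant, and we choose the next $\nu_i$ large enough for all
of them. Put $\ft_i=\fs_{r_0+i}\otimes L_{r_0+i}$. We obtain
\begin{equation}
\label{eq:Final}
D^{N,w}_X(z)=\sum_{\ft_1,\dots,\ft_{N-1}}
\pm\prod_{i=1}^{N-1}\SW_X(\ft_i)\cdot e_0\,
\operatorname{Res}\Big(\gamma_d\prod_{k,i}(m_k-m_i)^{o_{ki}}\Big),
\end{equation}
where $\operatorname{Res}$ is the iterated residue at
$m_r=m_{r-1},\dots,m_{r_0+2}=m_{r_0+1}$. If $b^+(X)$ is even, all the
Seiberg--Witten invariants are zero, and so both sides of \eqref{eq:Main}
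vanish. Assume from now on that $b^+(X)$ is odd.

We have $2c_1(L_{r_0+i})=c_1(\ft_i)-\nu_{r_0+i}\Lambda$ and
$\sum c_1(L_i)=w$, while $c_2(E)$ is determined by $\deg z$. So $\tau$ and the
auxiliary integers $r,\nu_i$ determine the signs, the factor $e_0$, and the
numbers $\ell$, $n_i$, $d_i$ and $o_{ki}$.

Since $b_1(X)=0$, the class $\alpha$ is a universal polynomial in the $m_i$,
the numbers $\langle w,h_k\rangle$, and the classes $\ch_i(\EE)/h_k$ of
positive degree. By Theorem \ref{thm:Local}, the coefficient of
$\prod\SW_X(\ft_i)$ in \eqref{eq:Final} is thus a polynomial in the arguments
of $P_\tau$, and this polynomial depends only on $\tau$, $r$ and the $\nu_i$.
Its degree is at most $d$, because a term of $\sL$ involving $h_k$ vanishes
when the variables $\vartheta_{ik}$ are set to zero. Its coefficients are
rational functions of $m_1,\dots,m_{r_0+1}$. Applying a fixed $\QQ$-linear
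projection from the field of rational functions to $\QQ$, we may take them to
be rational numbers.

This proves \eqref{eq:Main} with polynomials that depend on $r$ and the
$\nu_i$. To remove this dependence, regard the instances of \eqref{eq:Main},
for all $X$, $w$, $\Lambda$ and $h_k$, as linear equations over $\QQ$. The
unknowns are the coefficients of polynomials $P_\tau$ of degree at most $d$,
and each equation involves finitely many of them. Any finite set of these
equations has a solution, because $\nu_{r_0+1},r,\nu_{r_0+2},\dots,\nu_r$ can
be chosen, in that order, large enough for finitely many manifolds at once. A
linear system over a field is solvable if all its finite subsystems are. This
completes the proof.
\end{proof}

\end{document}
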